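\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\con}[1]{\overset{#1}{\longleftrightarrow}}
\DeclareMathOperator{\Good}{Good}
\DeclareMathOperator{\Arm}{Arm}
\DeclareMathOperator{\Far}{Far}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Absence of an unbounded vacant set for critical continuum percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

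\begin{abstract}
We study the vacant set of Poisson Boolean percolation in $\R^d$, $d\ge2$, with bounded random radii. We prove that all its components are bounded at the critical intensity, so that the phase transition is continuous. For $d\ge3$ this is new even for balls of a fixed radius. We also show that whenever the vacant set percolates, it does so in a thick slab. The proof does not use the Kozma--Nitzan inequality. It is based on an anti-concentration estimate for the logarithm of the volume of a cluster.
\end{abstract}

\section*{Introduction}

A basic question about a percolation model is whether an infinite cluster exists at the critical point. For Bernoulli percolation on $\Z^2$ the answer has been known to be negative since the work of Harris and Kesten~\cite{Kes}. The three-dimensional case was settled only recently. Kozma and Nitzan~\cite{KN} reduced it to a gluing inequality for independent percolation on finite graphs, and that inequality was proved in~\cite{Led,OAI}; see~\cite{BR,Gou,Jor} for expositions. The inequality also holds for independent hyperedges~\cite{OAI} and for the random-cluster model~\cite{JLS}, and it has been applied to long-range percolation~\cite{Pei}. In this paper we answer the question for a classical model to which those proofs do not apply: the complement of a union of random balls, also known as void percolation or the Swiss cheese model.

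Take a Poisson point process of intensity $\lambda$ in $\R^d$, and place at each point a closed ball whose radius has law $\mu$, independently of everything else. The \emph{vacant set} $\V$ consists of the points that lie in no ball. Write
\[
\theta^\star(\lambda):=\P_\lambda[\text{$0$ lies in an unbounded component of $\V$}],\qquad
\lambda_c^\star:=\sup\{\lambda\ge0:\theta^\star(\lambda)>0\}.
\]
Ahlberg, Tassion and Teixeira~\cite{ATT2} and Penrose~\cite{Pen} proved that $0<\lambda_c^\star<\infty$ exactly when $\mu$ has a finite moment of order $d$. In the plane, $\theta^\star(\lambda_c^\star)=0$ is known from Russo--Seymour--Welsh theory~\cite{Ale,ATT1,ATT2}. In higher dimensions, Duminil-Copin, Raoufi and Tassion~\cite{DRT} obtained exponential decay of vacant connections for $\lambda>\lambda_c^\star$ when the radii are bounded. To our knowledge, the critical point itself has not been treated in any dimension $d\ge3$.

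Throughout the paper we assume that
\begin{equation}\label{eq:B}\tag{\textbf B}
\mu\big((0,R]\big)=1\quad\text{for some }R<\infty.
\end{equation}
By scaling we may and do take $R=1$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and assume~\eqref{eq:B}. At intensity $\lambda_c^\star$, almost surely every vacant component is bounded. Moreover, $\theta^\star$ is continuous on $[0,\infty)$.
\end{theorem}

\begin{remark}
The proof needs bounded radii. We expect the theorem to hold under the moment condition of~\cite{ATT2,Pen}, but for $d\ge3$ we do not prove this.
\end{remark}

The same argument yields the analogue for $\V$ of the theorem of Grimmett and Marstrand~\cite{GM}. For the occupied set, see Dembin and Tassion~\cite{DT} and the references there.

\begin{theorem}\label{thm:slab}
Let $d\ge2$ and assume~\eqref{eq:B}. For every $\lambda<\lambda_c^\star$ there is $h<\infty$ such that $\V\cap(\R^2\times[-h,h]^{d-2})$ almost surely has an unbounded component.
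\end{theorem}

Both theorems follow from a finite-size criterion. For $x\in\Z^d$ and an integer $w\ge0$, let $\Lambda(x,w):=x+[-w-\frac12,w+\frac12]^d$. Define $\Good(w)$ as the event that
\begin{enumerate}[(i)]
\item a vacant path joins $\Lambda(0,w)$ to $\partial\Lambda(0,10w)$, and
\item every component of $\V\cap\Lambda(0,4w)$ that meets both $\Lambda(0,w)$ and $\partial\Lambda(0,4w)$ also meets each of the $2d$ boxes $\Lambda(\pm we_j,w)$.
\end{enumerate}

\begin{theorem}\label{thm:crit}
Let $d\ge2$ and assume~\eqref{eq:B}. If $\lambda>0$ and $\theta^\star(\lambda)>0$, then
\[
\limsup_{w\to\infty}\P_\lambda[\Good(w)]=1.
\]
\end{theorem}

\begin{remark}\label{rem:KN}
The proofs of the Kozma--Nitzan inequality rest, like the inequalities of van den Berg, H\"aggstr\"om and Kahn~\cite{BHK}, on the fact that conditioning on one cluster only takes room away from the others. This fails for $\V$. Revealing a vacant component also reveals that the balls which would overlap it are absent, and that helps other vacant paths nearby. We do not know whether the inequality holds for $\V$, and we do not use it.
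\end{remark}

It is easiest to explain the idea for Bernoulli percolation. Let $K$ be the cluster of a source $O$, let $T$ be a target, and let $S$ be a set of sites each of which is connected to $T$ with probability at least $p$. We would like to show that if $K$ reaches $S$, then it is likely to reach $T$. When $O$ misses $T$, the cluster $K$ is distributed as the cluster of $O$ after the deletion of an independent copy of the cluster of $T$. On average, this deletion removes at least a fraction $p$ of $K\cap S$. So if $O$ rarely reaches $T$, the law of $\log|K\cap S|$ is almost unchanged by a shift to the left, and must be very spread out. Conversely, if $|K\cap S|$ is known to lie between $m$ and $M$, then $O$ reaches $T$ with probability at least of order $p/\log(M/m)$.

A logarithmic loss can be repaid by crossing many shells, and we do this twice. First, taking $T$ sparse and random, we find a scale at which every long cluster is about as large as a typical one. At that scale, a counting argument shows that clusters can be steered along tubes of large aspect ratio. Second, we show that steering with aspect ratio $n$ implies steering with aspect ratio $n^2$ at a slightly larger scale. Iterating this gives Theorem~\ref{thm:crit}. For the vacant set the deletion identity is false, as explained in Remark~\ref{rem:KN}, and we control the error by a local surgery.

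Several ingredients are borrowed. Steering and successive shells go back to~\cite{BGN,GM}, and the aim of passing from $S$ to $T$ without changing the parameter is that of~\cite{KN}. The random targets are ghost fields in the sense of~\cite{AB}, and the counting argument is a form of mass transport. Performing a surgery on a canonically chosen path, so that its location can be recovered afterwards, is an idea of Duminil-Copin, Sidoravicius and Tassion~\cite{DST}.

Section~\ref{sec:prelim} fixes notation, deduces Theorems~\ref{thm:main} and~\ref{thm:slab} from Theorem~\ref{thm:crit}, and contains two lemmas. The anti-concentration estimate is proved in Section~\ref{sec:anti}, and Theorem~\ref{thm:crit} in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation}
We write $\omega$ for the Poisson process of balls. Distances and diameters refer to the supremum norm $\|\cdot\|$. Constants $c,C\in(0,\infty)$ depend only on $d$, $\mu$ and $\lambda$, and may change from line to line.

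We identify $x\in\Z^d$ with the closed \emph{block} $x+[-\frac12,\frac12]^d$, and a subset of $\Z^d$ with the union of its blocks. Thus $\Lambda(x,t)=\{y\in\Z^d:\|y-x\|\le t\}$, which we also use for real $t$. For $S\subset\Z^d$, let $S^{+j}$ be the set of sites within distance $j$ of $S$. Almost surely, a ball centred in $S$ meets only blocks of $S^{+1}$.

We write $X\con{D}Y$ if a vacant path in $D$ joins $X$ to $Y$. The \emph{cluster of $O$ in $D$} is the union of the components of $\V\cap D$ that meet $O$. A \emph{source} is a point or a block. For $K\subset\R^d$ and $S\subset\Z^d$, let $|K|_S$ be the number of blocks of $S$ that meet $K$, and put $|K|:=|K|_{\Z^d}$.

We shall use the following known facts.
\begin{itemize}
\item The Boolean model is ergodic and satisfies the FKG inequality~\cite{MR96}.
\item Almost surely there is at most one unbounded vacant component~\cite{MR94}.
\item Given $n$ balls, group the points of a block according to the set of balls that contain them. These classes have at most $C(n+1)^d$ connected components in total~\cite{BPR}. The components are semialgebraic, hence path-connected.
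\end{itemize}
The components of the vacant part of a block are called its \emph{pieces}. By the last fact, the number $N$ of pieces of a block satisfies $\E[N^2]<\infty$. Every piece contains a rational point. Therefore, if a probability bound holds for every point source, conditionally on a $\sigma$-field that determines the pieces of a block, we may sum it over those pieces at the cost of a factor $\E[N]$.

\paragraph{Derivation of Theorems~\ref{thm:main} and~\ref{thm:slab} from Theorem~\ref{thm:crit}}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:slab}]
Let $\lambda>0$ satisfy $\theta^\star(\lambda)>0$. Call $x\in w\Z^2\times\{0\}^{d-2}$ good if the translate of $\Good(w)$ by $x$ occurs. This defines a $25$-dependent site percolation on a copy of $\Z^2$. By~\cite{LSS}, there is an absolute constant $\eps>0$ such that it percolates whenever $\P[\Good(w)]>1-\eps$. Theorem~\ref{thm:crit} provides $w\ge2$ for which this holds at $\lambda$. As the event is local, it also holds at some $\lambda'>\lambda$.

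Work at intensity $\lambda'$, and let $x_0,x_1,\dots$ be an infinite self-avoiding path of good sites. Let $K$ be the component of $\V\cap(\R^2\times[-11w,11w]^{d-2})$ containing a path as in (i) around $x_0$. Its diameter is at least $9w$, so it is not contained in any $\Lambda(x_i,4w)$. By (ii), if $K$ meets $\Lambda(x_i,w)$ then it meets $\Lambda(x_{i+1},w)$. Hence $K$ is unbounded. By monotonicity and ergodicity, this proves Theorem~\ref{thm:slab}. It also shows that $\theta^\star(\lambda')>0$, so $\lambda<\lambda_c^\star$. Since $0<\lambda_c^\star<\infty$, we conclude that $\theta^\star(\lambda_c^\star)=0$. As every vacant component contains a rational point, all of them are then bounded.

Continuity follows by a standard argument. The function $\theta^\star$ is non-increasing and is a decreasing limit of continuous functions, so it is left-continuous. It vanishes on $[\lambda_c^\star,\infty)$. Finally, let $\lambda<\lambda'<\lambda_c^\star$ and couple all intensities monotonically. If $0$ is in an unbounded vacant component at $\lambda$, then by uniqueness a vacant path joins it to the unbounded vacant component at $\lambda'$. This path is compact, so almost surely it stays vacant at intensities slightly above $\lambda$. Hence $\theta^\star$ is right-continuous at $\lambda$.
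\end{proof}

From now on we fix $\lambda>0$ with $\theta^\star(\lambda)>0$, and we let $\theta>0$ be the probability that a given block meets an unbounded vacant component.

\paragraph{Reaching a prescribed box}
Let $\delta(w)$ be the supremum, over $z\in\Z^d$ with $\|z\|\le3w$, of the probability of the following event: the block $0$ contains a vacant point whose component has diameter at least $w$, but which is not connected to $\Lambda(z,w/6)$ in $\Lambda(0,4dw)$.

\begin{lemma}\label{lem:step}
We have $\delta(w)\to0$ as $w\to\infty$.
\end{lemma}

\begin{proof}
Let $B_\rho$ be the Euclidean ball of radius $\rho$ around $0$, and take $\rho=\|z\|_2$. We may assume that $\rho>w/6$, since otherwise $0\in\Lambda(z,w/6)$. For large $w$, the cap $\{y\in\partial B_\rho:\|y-z\|_2\le w/7\}$ lies in $\Lambda(z,w/6)$. The sphere $\partial B_\rho$ is covered by $k=k(d)$ rotated copies of this cap. Fix $\ell\ge d$. By rotation invariance and the FKG inequality, for large $w$,
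\[
\P[B_\ell\text{ is not connected to the cap in }B_\rho]\le\P[B_\ell\text{ meets no unbounded vacant component}]^{1/k}.
\]
The right-hand side tends to $0$ as $\ell\to\infty$. Only finitely many pieces meet $B_\ell$. So by uniqueness, almost surely for all large $w$, the points of $B_\ell$ whose vacant component has diameter at least $\sqrt w$ are all connected to each other in $\Lambda(0,w)$. Let $w\to\infty$ and then $\ell\to\infty$.
\end{proof}

\paragraph{A random path that is stable under adding edges}
Let $G$ be a finite graph with degrees at most $4$. Fix a starting vertex $v_0$ and a target set that can be reached from $v_0$. Given $v_0,\dots,v_t$, call a neighbour of $v_t$ \emph{viable} if it can be joined to the target in $G-\{v_0,\dots,v_t\}$. The \emph{guided walk} moves to a uniformly chosen viable neighbour, and stops when it hits the target. It is a version of the indefinitely growing self-avoiding walk of~\cite{KL}. A \emph{dead end at time $t$} is a component of $G-\{v_0,\dots,v_t\}$ that contains a neighbour of $v_t$ and no target vertex.

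\begin{lemma}\label{lem:walk}
\begin{enumerate}[(a)]
\item Let $v_0,\dots,v_k$ be a possible beginning of the guided walk. The dead ends at the times $t<k$ are disjoint from each other and from $\{v_0,\dots,v_k\}$.
\item Let $F$ be a set of edges such that the target can be reached from $v_0$ in $G-F$. Then the guided walk in $G$ avoids $F$ with probability at least $16^{-\#F}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be a dead end at time $t$, and let $t<t'\le k$. The vertex $v_{t'}$ is joined to the target in $G-\{v_0,\dots,v_t\}$, so it is neither in $P$ nor adjacent to $P$. Thus $P$ is still a component at time $t'$, and it contains no neighbour of $v_{t'}$. This proves (a).

For (b), let $v_0,\dots,v_k$ be a possible trajectory of the guided walk in $G-F$. Each of its steps is viable in $G$. Suppose that at time $t$ there are more viable neighbours in $G$ than in $G-F$. Then an endpoint of an edge of $F$ either equals $v_t$ or lies in a dead end of $G-F$ at time $t$. By (a), this happens at most $2\#F$ times, and each time it costs a factor at most $4$. So the probability of the trajectory in $G$ is at least $16^{-\#F}$ times its probability in $G-F$. Now sum over trajectories.
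\end{proof}

\section{Anti-concentration of the volume}\label{sec:anti}

In this section we fix finite sets $S\subset U\subset D\subset\Z^d$, an integer $\ell\ge100$ with $U^{+\ell}\subset D$, and a source $O$ disjoint from $U^{+\ell}$. Let $K$ be the cluster of $O$ in $D$, and let $\F$ be generated by the balls centred outside $U^{+\ell}$. The constants do not depend on these choices.

\begin{proposition}\label{prop:anti}
Let $T$ be a random subset of $U$, independent of $\omega$. Suppose that $\P[x\con{U}T]\ge p>0$ for every $x\in S$. Then for all $1\le m\le M$,
\[
\P\big[m\le|K|_S\le M\,\big|\,\F\big]\le\frac Cp\log\Big(\frac{2M}m\Big)\Big(\P[O\con{D}T\mid\F]+\#U\,e^{-\ell/100}\Big).
\]
\end{proposition}

All probabilities in the rest of this section are conditional on $\F$. For $A,T\subset U$ define
\[
\cC:=T\cup\{x\in\Z^d:x\con{U}T\},\qquad \Far:=\big\{O\con{D\setminus\cC^{+2}}A\setminus\cC^{+2}\big\}.
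\]
The next lemma replaces the deletion identity of the introduction.

\begin{lemma}\label{lem:surgery}
For all deterministic sets $A,T\subset U$,
\[
\P[O\con{D}A]\le\P[\Far]+C\,\P[O\con{D}T]+C\,\#U\,e^{-\ell/100}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:anti}]
Put $X:=|K|_S$ and fix $h>0$. Let $A$ contain each site of $S$ with probability $1-e^{-h}$, independently of everything else. Then $\P[O\con{D}A]=\E[1-e^{-hX}]$.

For $R\subset\Z^d$, the event $\{\cC=R\}$ is determined by $T$ and $\V\cap R$. Indeed, a vacant path from $T$ cannot leave $R$ without first touching a block outside $R$. So this event depends only on $T$ and the balls centred in $R^{+1}$. Connections in $D\setminus R^{+2}$ depend only on the other balls. Therefore
\[
\P[\Far]\le\sum_R\P[\cC=R]\;\E\big[1-e^{-h|K|_{S\setminus R}}\big]\le\E\big[1-e^{-(1-p)hX}\big].
\]
The second step is Jensen's inequality, together with $\P[x\in\cC]\ge p$ for $x\in S$. Averaging Lemma~\ref{lem:surgery} over $A$ and $T$ now gives
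\[
\E\big[e^{-(1-p)hX}-e^{-hX}\big]\le C\,\P[O\con{D}T]+C\,\#U\,e^{-\ell/100}.
\]
The integrand is non-negative, and it is at least $pe^{-2}$ when $1\le hX\le2$. Sum over $h=2^{-j}/m$ for $0\le j\le\log_2(M/m)$.
\end{proof}

To prove Lemma~\ref{lem:surgery}, we connect $O$ to $T$ at a place where a path from $O$ to $A$ comes close to $\cC$. Removing balls may also open passages that we did not intend to open, which makes the place hard to recover. Lemma~\ref{lem:walk} deals with a bounded number of such passages, and we seal off all the others.

\begin{proof}[Proof of Lemma~\ref{lem:surgery}]
\emph{Step 1: a graph.}
Call the balls of $\omega$ \emph{hard}. Add an independent copy of the balls centred in $U^{+\ell}$, and call these \emph{soft}. Soft balls cover nothing, and serve only to subdivide space. Write $\xi$ for the joint configuration.

In each block of $D$, group the points according to the set of balls of $\xi$ that contain them. The connected components of these classes are the \emph{cells} of the block. Two cells, of the same block or of different blocks, are adjacent if their union is connected. Replace a cell with $k$ neighbours by a path of $\max(k,1)$ vertices, one for each neighbour, in an order determined by these cells alone. For each pair of adjacent cells, join the two corresponding vertices. The resulting graph $\Gamma$ has degrees at most $3$, and it does not depend on which balls are hard. We say that a vertex is in a set of blocks if its block belongs to that set.

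Let $G$ be the subgraph of $\Gamma$ spanned by the vacant cells. The cells along a path of $G$ have a connected union. Conversely:
\begin{equation}\label{eq:cells}
\parbox{0.85\textwidth}{if a connected subset of $\V$ is contained in $J\subset D$, then the cells of the blocks of $J$ that meet it span a connected subgraph of $G$.}
\end{equation}

\emph{Step 2: two walks.}
To start a guided walk from a set of vertices $u_1,\dots,u_k$, listed in a fixed order, we add a path of \emph{auxiliary} vertices $s_1,\dots,s_k$ and the edges $s_iu_i$, and we start at $s_1$.

The \emph{first walk} starts from the vertices of $G$ whose cells meet $O$. Its target is the set of vertices in $A$. Given the first walk, the \emph{second walk} starts from the vertices of $G$ in $T$. Its target is the set of non-auxiliary vertices visited by the first walk. Let $\pi(\xi,z)$ be the probability, given $\xi$, that both targets are reachable and that the second walk ends in the block $z$. Then
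\begin{equation}\label{eq:kraft}
\sum_z\pi(\xi,z)\le\mathbf 1\{O\con{D}T\}.
\end{equation}

\emph{Step 3: the place of the surgery.}
Let $\nu$ be a large integer, chosen in Step 6. A block of $U^{+\ell}$ is \emph{wild} if more than $\nu$ balls of $\xi$ are centred in it, and \emph{tame} otherwise. Blocks are wild independently, with probability $\eps\le(2\lambda)^\nu/\nu!$. Let $\Xi(y)$ consist of $y$ and of the sites that can be reached from $y$ by jumps of length at most $41$ onto wild sites. If $83^d\eps\le1/e$, counting paths shows that
\begin{equation}\label{eq:small}
\Xi(y)^{+40}\subset U^{+\ell}\quad\text{for all }y\in U^{+3},
\end{equation}
except with probability $C\,\#U\,e^{-\ell/100}$. Let $\mathcal B$ be the event that \eqref{eq:small} holds, that $O\con{D}A$, and that neither $\Far$ nor $O\con{D}T$ occurs. It is enough to prove that $\P[\mathcal B]\le C\,\P[O\con{D}T]$.

On $\mathcal B$, the first walk $\gamma$ must visit $\cC^{+2}$. Let $y$ be the first block of $\cC^{+2}$ that it visits, and put $\Xi:=\Xi(y)$ and $W:=\Xi^{+20}$. The union of the blocks of $W$ is connected, and all blocks of $W^{+20}\setminus\Xi$ are tame.

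Let $x_1$ and $x_2$ be the blocks of the first and of the last vertex of $\gamma$ in $W^{+7}$. If $T$ contains a site of $W^{+7}$, let $x_3$ be such a site. Otherwise, since $\cC$ contains a site of $W$, there is a path $\beta$ in $G$ from a vertex in $T$ to a vertex in $W^{+7}$. Stop it at its first vertex in $W^{+7}$, and let $x_3$ be the block of that vertex. We make these choices by a fixed rule.

Call $\sigma=(y,\Xi,x_1,x_2,x_3)$ the \emph{label} of $\gamma$. Let $q_\sigma(\xi)$ be the probability, given $\xi$, that the first walk has label $\sigma$, with $q_\sigma=0$ outside $\mathcal B$. Then
\begin{equation}\label{eq:labels}
\P[\mathcal B]=\sum_\sigma\E[q_\sigma(\xi)].
\end{equation}

\emph{Step 4: the surgery.}
Fix a label $\sigma$. Join each $x_i$ to $W$ by a shortest path of sites with steps of length $1$, and let $H$ be the set of sites of these three paths outside $W$. Then $H\subset W^{+7}$ and $\#H\le21$. Put $Y:=W^{+2}\cup H^{+2}$.

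Fix $k_0$ such that, with positive probability, at most $k_0$ hard balls are centred in a given block and they cover it. A \emph{plug} is a sample of these balls conditioned on that event. We obtain $\xi'$ from $\xi$ as follows:
\begin{itemize}
\item delete all balls centred in $W^{+1}$;
\item make soft all balls centred in $H^{+1}\setminus W^{+1}$;
\item add an independent plug to each block of $W^{+3}\setminus Y$.
\end{itemize}
Primes will refer to $\xi'$. If $q_\sigma(\xi)>0$, the following properties hold.
\begin{enumerate}[(P1)]
\item The blocks of $W\cup H$ are vacant in $\xi'$. Hence their vertices span a connected subgraph of $G'$.
\item In blocks outside $Y$ we have $\V'\subset\V$. In blocks outside $W^{+4}$ we have $\V\subset\V'$.
\item The graphs $\Gamma$ and $\Gamma'$ have the same vertices outside $W^{+6}$, and these have the same neighbours in both graphs.
\item Every edge of $G'$ that leaves $Y$ has both endpoints in $H^{+3}$. Each of $G$ and $G'$ has at most $b$ vertices in $H^{+3}$, where $b$ depends only on $d$, $k_0$ and $\nu$.
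\end{enumerate}
The first two are immediate. For (P3), note that $\xi$ and $\xi'$ have the same balls, up to hardness, outside $W^{+3}$, and so they have the same cells outside $W^{+4}$. The first part of (P4) holds because $W^{+3}\setminus Y$ is covered. The second holds because the blocks of $H^{+5}$ are tame in $\xi$.

\emph{Step 5: the walks find the surgery.}
We claim that there is $c_\nu>0$, independent of $\sigma$, such that
\begin{equation}\label{eq:find}
\sum_{z\in Y}\pi(\xi',z)\ge c_\nu\,q_\sigma(\xi).
\end{equation}
Let $\gamma$ be a possible trajectory in $G$ with label $\sigma$, and let $v_0,\dots,v_k$ be its part up to the first vertex in $W^{+7}$. By (P1)--(P3), this part is also a path in $G'$. It extends to a path $\hat\gamma$ of $G'$ that ends in $A$: go through $W\cup H$ to the block $x_2$, and then follow what remains of $\gamma$, if anything, after its last vertex in $W^{+7}$. In particular, each of the steps $v_0,\dots,v_k$ is viable in $G'$.

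We first compare the probabilities of these steps in the two graphs. Let $t<k$ with $v_t$ not in $H^{+3}$, and suppose that a neighbour $u$ of $v_t$ is viable in $G'$ but not in $G$. Then $u$ is outside $Y$ and outside $W^{+6}$. By (P2) and (P3) it is a vertex of $G$, so it lies in a dead end $P$ of $G$ at time $t$.

Take a path in $G'-\{v_0,\dots,v_t\}$ from $u$ to the target, and stop it just before it enters $Y$, if it does. By (P4), it ends in a block of $A$ or of $H^{+3}$. Its vertices outside $W^{+6}$ belong to $G$. By (P2) and~\eqref{eq:cells}, each maximal stretch of the path in $W^{+7}$ can be replaced by a path of $G$ in $W^{+7}$. The replacement has the same endpoints, except that a final stretch need only end in the same block. It avoids $v_0,\dots,v_t$, because these are outside $W^{+7}$. So $P$ has a vertex in $A$ or in $H^{+3}$, and the former is impossible for a dead end.

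By Lemma~\ref{lem:walk}(a) and (P4), there are thus at most $b$ times $t<k$ at which $G'$ has a viable neighbour that $G$ does not have. Hence
\begin{equation}\label{eq:start}
\parbox{0.85\textwidth}{the probability that the first walk begins with $v_0,\dots,v_k$ in $G'$ is at least $4^{-b}$ times the same probability in $G$.}
\end{equation}

Next, let $\cK$ consist of the auxiliary vertices of the first walk and of the vertices of $G'$ outside $Y$ whose cells lie in $K$. Here $K$ is still the cluster in $\xi$. By (P2), a neighbour of $\cK$ is either in $\cK$ or in $Y$. Since $K$ does not meet $T$, no vertex of $\cK$ is in $T$. By (P4), at most $3b$ edges of $G'$ leave $Y$.

Suppose that the first walk in $G'$ begins with $v_0,\dots,v_k$. It then continues as a guided walk in $G'-\{v_0,\dots,v_{k-1}\}$. Let $F$ be the set of edges that leave $Y$ and do not lead to $\cK$. The path $\hat\gamma$ avoids $F$. So by Lemma~\ref{lem:walk}(b), with probability at least $16^{-3b}$ the first walk visits only $\cK$ and vertices in $Y$.

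Suppose that this happens too, and now let $F$ be the set of edges from $Y$ to $\cK$. The vertex $v_k$ can be reached from $T$ without visiting $\cK$: follow $\beta$, if $x_3\notin T$, and then go through $W\cup H$. By Lemma~\ref{lem:walk}(b), with probability at least $16^{-3b}$ the second walk avoids $F$. In that case it never enters $\cK$, so it ends in $Y$.

Distinct segments $v_0,\dots,v_k$ give disjoint events. Summing~\eqref{eq:start} over them proves~\eqref{eq:find}, with $c_\nu=4^{-b}16^{-6b}$.

\emph{Step 6: the cost of the surgery.}
If $q_\sigma(\xi)>0$, then the blocks of $\Xi\setminus\{y\}$ are wild and those of $W^{+20}\setminus\Xi$ are tame. Call this event $\mathcal A_\sigma$. Both $\mathcal A_\sigma$ and the surgery factorize over blocks. In each block, the law of $\xi'$ restricted to $\mathcal A_\sigma$ has a bounded density with respect to the law of $\xi$:
\begin{itemize}
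\item for an emptied block the density is at most $e^{2\lambda}$, and at most $\eps e^{2\lambda}$ if the block is required to be wild;
\item for a softened block it is at most $2^\nu$;
\item for a plugged block it is at most $C2^{\nu+k_0}$, since doubling the intensity of the hard balls has density at most $2^n$ on configurations with $n$ balls.
\end{itemize}
At most $C\#\Xi$ blocks are modified. So there is $C_1$, independent of $\nu$, such that~\eqref{eq:find} gives
\[
c_\nu\,\E[q_\sigma(\xi)]\le\sum_{z\in Y}\E\big[\pi(\xi',z)\mathbf 1_{\mathcal A_\sigma}\big]\le\eps^{\#\Xi-1}\,2^{C_1\nu\#\Xi}\sum_{z\in Y}\E[\pi(\xi,z)].
\]
The set $\Xi$ is connected by jumps of length at most $41$, and $Y\subset\Xi^{+29}$. Hence, for a given $z$, there are at most $C_2^j$ labels with $\#\Xi=j$ and $z\in Y$, where $C_2=C_2(d)$. Choose $\nu$ so large that $C_2\,2^{C_1\nu}\eps\le\frac12$ and $83^d\eps\le1/e$. Then~\eqref{eq:labels} and~\eqref{eq:kraft} give $\P[\mathcal B]\le(c_\nu\eps)^{-1}\P[O\con{D}T]$, as required.
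\end{proof}

\section{Proof of Theorem~\ref{thm:crit}}\label{sec:proof}

Throughout this section $L$ is a large integer, and $\bar M:=(2L+1)^d$. The constants do not depend on $L$.

\paragraph{Crossing shells}
A \emph{setting} consists of a centre $a\in\Z^d$, integers $0\le t<s\le L$, a finite set $D\supset\Lambda(a,s)$ of blocks, and a source $O$ disjoint from $\Lambda(a,s)$. We write $\Sigma(t,s)$ for the set of sites $x$ with $t<\|x-a\|\le s$, and $\F_t$ for the $\sigma$-field generated by the balls centred outside $\Lambda(a,t)$. Let $K_t$ be the cluster of $O$ in $D\setminus\Lambda(a,t+1)$, and let
\[
\Arm_t:=\{O\con{D}\Lambda(a,t+1)\}=\{K_t\text{ meets }\Lambda(a,t+1)\}.
\]
Both are $\F_t$-measurable, and both increase as $t$ decreases.

\begin{definition}\label{def:m}
For an integer $1\le r\le L$, let $m(r)$ be the largest integer $m\le\bar M$ such that, in every setting with $s=t+r$,
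\[
\P\big[\Arm_t,\ |K_t|_{\Sigma(t,s)}<m\,\big|\,\F_s\big]\le\tfrac12\quad\text{almost surely}.
\]
\end{definition}

Clearly $m(r)\ge1$. We fix an integer $r\in[L^{1/4},L]$ that maximizes $m(r)r^{-20d}$, and we write $m:=m(r)$. Comparing with $\lceil L^{1/4}\rceil$ and using $m\le\bar M$, we get for large $L$ that
\begin{equation}\label{eq:record}
r\le L^{1/3},\qquad\text{and}\qquad m(r')\le(r'/r)^{20d}\,m\quad\text{for }r\le r'\le L.
\end{equation}
Applying Definition~\ref{def:m} to $k$ successive shells shows that, in every setting with $s=t+kr$,
\begin{equation}\label{eq:heavy}
\P\big[\Arm_t,\ |K_t|_{\Sigma(t,s)}<m\,\big|\,\F_s\big]\le2^{-k}.
\end{equation}

\begin{lemma}\label{lem:shell}
Consider a setting with $s=t+10nw$, where $n\ge1$ and $w\ge r$ are integers, and put $\Sigma:=\Sigma(t,s)$. Let $T\subset\Z^d$ be deterministic, or random with independent sites and independent of $\omega$. Suppose that each $x\in\Sigma$ is connected to $T$ in
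\[
\big\{y\in\Z^d:\big|\|y-a\|-\|x-a\|\big|\le w\big\}
\]
with probability at least $\theta/20$. Then for every $M\ge m$,
\[
\P\big[\Arm_t,\ |K_t|_\Sigma\le M,\ |K_t|_{\Sigma\cap T}=0\,\big|\,\F_s\big]\le\exp\Big(-\frac{cn}{\log(2M/m)}\Big).
\]
\end{lemma}

\begin{proof}
We may assume that $M\le\bar M$. First let $n=1$, and call the event $E$. Set
\[
S:=\Sigma(t+5w,t+5w+r),\qquad U:=\Sigma(t+3w,t+8w),\qquad\eta:=\P\big[|K_t|_{U\cap T}>0\,\big|\,\F_s\big].
\]
By Definition~\ref{def:m}, $\P[\Arm_t,\,|K_t|_S<m\mid\F_s]\le\frac12$. Apply Proposition~\ref{prop:anti} with domain $D\setminus\Lambda(a,t+1)$, target $U\cap T$ and $\ell=w$, and average down to $\F_s$. This gives
\[
\P[E\mid\F_s]\le\tfrac12+C\log(2M/m)\big(\eta+\bar Me^{-w/100}\big)\le\tfrac58+C\eta\log(2M/m),
\]
because $w\ge L^{1/4}$ and $L$ is large. On the other hand, $\P[E\mid\F_s]\le1-\eta$. Whatever the value of $\eta$, one of these two bounds is at most $1-c/\log(2M/m)$.

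For general $n$, the event implies the corresponding event in each of $n$ successive shells of width $10w$. Condition on these shells from the outside inwards, revealing $T$ together with the balls.
\end{proof}

\paragraph{Typical clusters are not much larger than crossing clusters}

\begin{lemma}\label{lem:mass}
Let $w$ be an integer with $r\le w\le L^{1/2}$, and let $K$ be the cluster of the block $0$ in $\Lambda(0,w)$. Then
\[
\P\big[|K|>(Cw/r)^{40d}\,m\big]\le\theta/10.
\]
\end{lemma}

\begin{proof}
Let $V\ge m$ be an integer with $\P[|K|\ge V]\ge\theta/10$, so that $V\le\bar M$. We must show that $V/m\le(Cw/r)^{40d}$.

Let $T$ contain each site independently with probability $1/V$. Every block $x$ is connected to $T$ in $\Lambda(x,w)$ with probability at least $(1-e^{-1})\theta/10\ge\theta/20$. So Lemma~\ref{lem:shell} applies. Take $M=V$ and $n=\lceil C\log(2V/m)\rceil$, with $C$ so large that its bound is at most $1/10$. Note that $r':=10nw\le L$.

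Given $\omega$, a set of fewer than $V$ sites avoids $T$ with probability at least $(1-1/V)^{V-1}\ge1/e$. Hence, in every setting with $s=t+r'$,
\[
\P\big[\Arm_t,\ |K_t|_{\Sigma(t,s)}<V\,\big|\,\F_s\big]\le e/10<\tfrac12.
\]
This means that $m(r')\ge V$. By~\eqref{eq:record},
\[
V/m\le\big(C\log(2V/m)\,w/r\big)^{20d}\le(Cw/r)^{20d}\sqrt{V/m}.\qedhere
\]
\end{proof}

\paragraph{Steering}

\begin{definition}
A \emph{route with step $w$} is a sequence $x_0,\dots,x_k$ in $\Z^d$ whose increments belong to $\{\pm we_1,\dots,\pm we_d\}$. Its \emph{tube} is $\bigcup_i\Lambda(x_i,10dw)$. We call the pair $(w,n)$ \emph{steerable} if, for every route with step $w$ and $k\le n$, the block $x_0$ is connected to $\Lambda(x_k,w)$ in the tube with probability at least $\theta/2$.
\end{definition}

In what follows, $n_0$ is a sufficiently large constant, and $L$ is sufficiently large in terms of $n_0$.

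\begin{lemma}\label{lem:base}
The pair $(12n_0r,n_0)$ is steerable.
\end{lemma}

\begin{proof}
Put $w:=12n_0r$, and fix a route with step $w$ and $1\le k\le n_0$; the case $k=0$ is trivial. Let $D:=\bigcup_i\Lambda(x_i,5dw)$ and $R_i:=\Lambda(x_i,w/3)$. For $i<k$, call a piece of a block of $R_i$ \emph{$i$-defective} if its vacant component has diameter at least $w$, while its cluster in $D$ meets fewer than $m$ blocks of $R_{i+1}$.

Fix a block of $R_i$. By Lemma~\ref{lem:step} and the Cauchy--Schwarz inequality, the expected number of its $i$-defective pieces that are not connected to $\Lambda(x_{i+1},w/6)$ in $D$ is at most $C\sqrt{\delta(w)}$. For the other pieces we use~\eqref{eq:heavy}, with centre $x_{i+1}$, $t=w/6$ and $s=w/3$. It shows that their expected number is at most $\E[N]\,4^{-n_0}$. So if $\Delta$ is the number of $i$-defective pieces, summed over $i<k$, then
\[
\E[\Delta]\le Cn_0\,\#R_0\big(\sqrt{\delta(w)}+4^{-n_0}\big).
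\]

By Lemma~\ref{lem:mass}, the cluster in $D$ of a given block of $R_0$ meets at most $M:=(Cn_0^2)^{40d}m$ blocks, except with probability $\theta/10$. Call a component $K$ of $\V\cap D$ \emph{lost} if it has diameter at least $w$, satisfies $|K|\le M$, and misses $R_k$. We claim that a lost component contains at least $(m/M)|K|_{R_0}$ of the pieces counted by $\Delta$. If $|K|_{R_1}<m$, then all its pieces in $R_0$ are $0$-defective. Otherwise there is $1\le i<k$ with $|K|_{R_i}\ge m>|K|_{R_{i+1}}$, and then $K$ contains at least $m$ pieces that are $i$-defective. This proves the claim.

It follows that at most $(M/m)\Delta$ blocks of $R_0$ meet a lost component. A block of $R_0$ that meets an unbounded vacant component also meets a component of $\V\cap D$ of diameter at least $w$. Therefore
\[
\frac1{\#R_0}\sum_{x\in R_0}\P[x\con{D}R_k]\ge\theta-\frac\theta{10}-Cn_0^{80d+1}\big(\sqrt{\delta(w)}+4^{-n_0}\big).
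\]
This is at least $\theta/2$ if we choose $n_0$ large and then $L$ large. Pick $x\in R_0$ for which the summand is at least $\theta/2$, and translate by $x_0-x$. The translate of $D$ lies in the tube, and that of $R_k$ lies in $\Lambda(x_k,w)$.
\end{proof}

Steering inside thin shells gives a cluster that crosses them many chances to reach a prescribed box.

\begin{lemma}\label{lem:glue}
Let $(w,n)$ be steerable, with $w\ge r$, $n\ge n_0$ and $nw\le L$, and put $w':=\lfloor nw/(12d)\rfloor$. Let $a\in\Z^d$ and $e\in\{\pm e_1,\dots,\pm e_d\}$. Let $D\supset\Lambda(a,2w')$ be finite, let $O$ be a source disjoint from $\Lambda(a,2w')$, and let $K$ be its cluster in $D$. Then for every $M\ge m$,
\[
\P\big[K\text{ meets }\Lambda(a,w')\text{ but not }\Lambda(a+w'e,w'),\ |K|_{\Lambda(a,2w')}\le M\,\big|\,\F_{2w'}\big]\le\exp\Big(-\frac{cn}{\log(2M/m)}\Big).
\]
\end{lemma}

\begin{proof}
Put $T:=\Lambda(a+w'e,w')$, and let $x$ be a site with $u:=\|x-a\|\in[w',3w'/2]$. The sites of $x+w\Z^d$ in $\Lambda(a,u)$ form a box of that lattice, whose sides have at most $3w'/w$ steps. Every site on the boundary of this box has distance between $u-w$ and $u$ from $a$. The site $x$ is on the boundary, and so is some site $x'$ within distance $w$ of $a+ue$.

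Since $d\ge2$, a route on the boundary joins $x$ to $x'$ in at most $9dw'/w\le n$ steps: go to a corner, then along edges to a corner of a face containing $x'$, and then to $x'$. The distances from $a$ of the sites of its tube differ from $u$ by at most $11dw$. Moreover $\Lambda(x',w)\subset T$, because $w'\ge4w$.

So Lemma~\ref{lem:shell} applies with $t=w'$, with $11dw$ in place of $w$, and with $\lfloor w'/(220dw)\rfloor\ge cn$ shells. Our event is contained in the event of that lemma.
\end{proof}

\begin{lemma}\label{lem:induct}
Let $(w,n)$ be steerable, with $r\le w\le n^2r$ and $n_0\le n\le L^{1/100}$. Then $(w',n^2)$ is steerable, where $w'=\lfloor nw/(12d)\rfloor$, and $r\le w'\le n^3r$.
\end{lemma}

\begin{proof}
The bounds on $w'$ are clear. Fix a route with step $w'$, with $x_0=0$ and $k\le n^2$. Let $D$ be its tube, and let $K$ be the cluster of the block $0$ in $D$. Let $i_0$ be the last index with $\|x_{i_0}\|\le3w'$. By Lemma~\ref{lem:step}, $K$ meets $\Lambda(x_{i_0},w')$ with probability at least $\theta-\delta(w')$.

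We have $D\subset\Lambda(0,2n^5r)$, and $2n^5r\le L^{1/2}$. By Lemma~\ref{lem:mass}, $|K|\le M:=(Cn^5)^{40d}m$, except with probability $\theta/10$. For $i_0\le i<k$ we have $\|x_i\|\ge3w'$, so Lemma~\ref{lem:glue} applies with $a=x_i$ and $a+w'e=x_{i+1}$. A union bound gives
\[
\P[K\text{ meets }\Lambda(x_k,w')]\ge\theta-\delta(w')-\frac\theta{10}-n^2e^{-cn/\log n}\ge\frac\theta2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Start from Lemma~\ref{lem:base}, and apply Lemma~\ref{lem:induct} as long as $n\le L^{1/100}$. We end with a steerable pair $(w,n)$ such that
\[
L^{1/100}<n\le L^{1/50}\qquad\text{and}\qquad r\le w\le n^2r.
\]
In particular $nw\le L$. Put $w':=\lfloor nw/(12d)\rfloor$, which is at least $L^{1/4}$.

Every component of $\V\cap\Lambda(0,4w')$ that meets $\partial\Lambda(0,4w')$ contains a piece of a block at distance $4w'$ from $0$. There are at most $\bar M$ such blocks, and their pieces are $\F_{2w'}$-measurable. Apply Lemma~\ref{lem:glue} with $a=0$, $D=\Lambda(0,4w')$ and $M=\bar M$, so that the condition on the volume is automatic. Summing over the pieces and over the $2d$ directions, we find that
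\[
\P\big[\text{(ii) fails in }\Good(w')\big]\le2d\,\bar M\,\E[N]\exp\big(-cL^{1/100}/\log L\big).
\]
This tends to $0$ as $L\to\infty$. Condition (i) holds as soon as $\Lambda(0,w')$ meets an unbounded vacant component, and by ergodicity this has probability tending to $1$. Hence $\P[\Good(w')]\to1$ as $L\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ATT1} D.~Ahlberg, V.~Tassion and A.~Teixeira. Sharpness of the phase transition for continuum percolation in $\R^2$. \emph{Probab. Theory Related Fields} 172 (2018), 525--581.

\bibitem{ATT2} D.~Ahlberg, V.~Tassion and A.~Teixeira. Existence of an unbounded vacant set for subcritical continuum percolation. arXiv:1706.03053, 2017.

\bibitem{AB} M.~Aizenman and D.~J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108 (1987), 489--526.

\bibitem{Ale} K.~S. Alexander. The RSW theorem for continuum percolation and the CLT for Euclidean minimal spanning trees. \emph{Ann. Appl. Probab.} 6 (1996), 466--494.

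\bibitem{BGN} D.~J. Barsky, G.~R. Grimmett and C.~M. Newman. Percolation in half-spaces: equality of critical densities and continuity of the percolation probability. \emph{Probab. Theory Related Fields} 90 (1991), 111--148.

\bibitem{BPR} S.~Basu, R.~Pollack and M.-F. Roy. On the Betti numbers of sign conditions. \emph{Proc. Amer. Math. Soc.} 133 (2005), 965--974.

\bibitem{BHK} J.~van den Berg, O.~H\"aggstr\"om and J.~Kahn. Some conditional correlation inequalities for percolation and related processes. \emph{Random Structures Algorithms} 29 (2006), 417--435.

\bibitem{BR} A.~Blanc-Renaudie. Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$. arXiv:2610.10502, 2026.

\bibitem{DT} B.~Dembin and V.~Tassion. Almost sharp sharpness for Poisson Boolean percolation. arXiv:2209.00999, 2022.

\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Subcritical phase of $d$-dimensional Poisson--Boolean percolation and its vacant set. \emph{Ann. H. Lebesgue} 3 (2020), 677--700.

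\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius and V.~Tassion. Absence of infinite cluster for critical Bernoulli percolation on slabs. \emph{Comm. Pure Appl. Math.} 69 (2016), 1397--1411.

\bibitem{Gou} J.-B. Gou\'er\'e. On the proof of the Kozma--Nitzan conjecture. arXiv:2610.30063, 2026.

\bibitem{GM} G.~R. Grimmett and J.~M. Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430 (1990), 439--457.

\bibitem{JLS} J.~Jiang, S.~Lang and Y.~Sun. A connection inequality for the random-cluster model. arXiv:2610.26419, 2026.

\bibitem{Jor} J.~Jorritsma. Exploration-based proof of the Kozma--Nitzan inequality. arXiv:2612.12949, 2026.

\bibitem{Kes} H.~Kesten. The critical probability of bond percolation on the square lattice equals $1/2$. \emph{Comm. Math. Phys.} 74 (1980), 41--59.

\bibitem{KN} G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397, 2024.

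\bibitem{KL} K.~Kremer and J.~W. Lyklema. Indefinitely growing self-avoiding walk. \emph{Phys. Rev. Lett.} 54 (1985), 267--269.

\bibitem{Led} J.~Leder. $\theta(p_c)=0$ for Bernoulli bond percolation on $\Z^d$ in all dimensions $d\ge2$, in Lean 4/Mathlib. Formalization, Anthropic, 2026.

\bibitem{LSS} T.~M. Liggett, R.~H. Schonmann and A.~M. Stacey. Domination by product measures. \emph{Ann. Probab.} 25 (1997), 71--95.

\bibitem{MR94} R.~Meester and R.~Roy. Uniqueness of unbounded occupied and vacant components in Boolean models. \emph{Ann. Appl. Probab.} 4 (1994), 933--951.

\bibitem{MR96} R.~Meester and R.~Roy. \emph{Continuum Percolation}. Cambridge University Press, 1996.

\bibitem{OAI} OpenAI. Critical bond and site percolation on the cubic lattice. Preprint, 2026.

\bibitem{Pei} Y.~R. Pei. No infinite cluster at criticality for long-range percolation with fast-decaying interactions. arXiv:2611.01490, 2026.

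\bibitem{Pen} M.~D. Penrose. Non-triviality of the vacancy phase transition for the Boolean model. arXiv:1706.02197, 2017.

\end{thebibliography}

\end{document}
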